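\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sy}{\mathcal S}
\newcommand{\ep}{\varepsilon}
\newcommand{\bG}{\overline G}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Driven curvature flows in periodic media]{Homogenization of driven, fully nonlinear curvature flows in periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove homogenization for compact fronts moving by uniformly parabolic curvature laws with rapidly oscillating periodic coefficients. The dimension is arbitrary, and the law may be fully nonlinear and contain a driving force of any size and sign. The limit is determined by two kinds of effective velocities: (i) those given by the usual cell problem at irrational normals, and (ii) speeds of waves whose slope against a lattice hyperplane is of order $\sqrt\ep$, where $\ep$ is the period. The second kind cannot be ignored. We give a smooth quasilinear law with constant driving force for which the formally averaged law is forced mean curvature flow and all planes have the same speed, but the limit is a different motion. The proof compares solutions with two unrelated periods directly.
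\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we show that fronts driven through a periodic medium by curvature and a bounded force converge when the period tends to zero. We also identify the effective quantities that determine the limit, and we find that some of them live on an intermediate length scale.

Curvature driven fronts model phase boundaries and other interfaces in materials. In a heterogeneous material with period $\ep$, the law of motion takes the form
\begin{equation}\label{law}
V=G\big(X,n,\tfrac x\ep\big),
\end{equation}
where $n$ is the outer normal of a moving set in $\R^d$, $d\ge2$, $V$ is the normal velocity, and $X$ is the second fundamental form, taken to be negative on balls. The function $G$ is uniformly elliptic in $X$ and periodic in its last argument. The main example is
\begin{equation}\label{ql}
m\big(\tfrac x\ep,n\big)V=\tr\big[a\big(\tfrac x\ep,n\big)X\big]+f\big(\tfrac x\ep,n\big),
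\end{equation}
with drag $m>0$, stiffness $a>0$, and driving force $f$. To pass through singularities we use the level set formulation \cite{Giga}. The sets $\{u>\ell\}$ move by \eqref{law} when
\begin{equation}\label{ls}
u_t=|Du|\,G\Big(\frac{P_nD^2u\,P_n}{|Du|},\,n,\,\frac x\ep\Big),\quad n=-\frac{Du}{|Du|},\qquad\text{in }\R^d\times(0,\infty),
\end{equation}
where $P_n=I-n\otimes n$. The question is whether solutions $u^\ep$ with fixed initial data converge as $\ep\to0$.

Most work on fronts in periodic media concerns the hyperbolic scaling, where curvature disappears in the limit, see e.g. \cite{LS,CM}. In the scaling \eqref{law} curvature survives. A front then averages the medium only along its tangent hyperplane, which is dense in the torus only if the normal is irrational. As a result, effective velocities can be discontinuous at every rational normal. For the planar flow $V=\tr X+f(x/\ep)$, discontinuous speeds were studied in \cite{CB,CNV}. Cesaroni, Novaga, and Valdinoci \cite{CNV} solved the homogenization problem for this flow in special cases, and the lack of a general convergence result is noted in \cite{BMN}. For the model equation $u_t=\Delta u+f(u/\ep)$, the limit is identified in \cite{CDN} in one dimension, and for some classes of data in higher dimensions. Feldman and Huang \cite{FH} homogenize a related Neumann problem by means of a comparison principle with facets.

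The closest work is that of Morfe \cite{Mo}. When there is no driving force, $G(0,n,y)=0$, he proves homogenization for general $G$ if $d=2$, and for \eqref{ql} with $C^{2,\alpha}$ coefficients if $d\geq3$. He leaves the fully nonlinear case open for $d\ge3$. For \eqref{ql} with a constant force $f\ne0$, he proves convergence for planar initial fronts. To our knowledge, convergence for general compact fronts has been open for the driven law \eqref{ql}, even in the plane.

Without a force, flat pieces of the front do not move, and this makes the discontinuities harmless. With a force, facets with rational normals have their own dynamics. When the stiffness and drag oscillate as well, we will see that these dynamics cannot be read off from the effective law or from the speeds of planes. Hence no uniqueness theorem or selection rule based on these quantities alone can identify the limit.

\medskip
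\noindent\textbf{Main contributions:}

\medskip
\noindent(a) \emph{Homogenization of general driven laws}, Theorem \ref{thm:main}. The whole family $u^\ep$ converges for all times and in every dimension. We assume no convexity, no variational structure, and no sign or smallness condition on the force.

\medskip
\noindent(b) \emph{A complete set of effective data}, Theorem \ref{thm:comp}. To each rational normal $e$ we attach a function $H_e$ on a closed $(d-1)$-dimensional ball. It records the speeds of fronts tilted from $e$ by an angle of order $\sqrt\ep$. The limit depends only on these functions and on the effective law $\bG$ at irrational normals, and the dependence is monotone.

\medskip
\noindent(c) \emph{Failure of the averaged law}, Theorem \ref{thm:ex}. For
\begin{equation}\label{example}
\Big(1+\tfrac12\sin\tfrac{2\pi x_d}{\ep}\Big)V=\frac{\tr X}{1+\frac12\cos\frac{2\pi x_d}{\ep}}+1,
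\end{equation}
the effective law is $V=\tr X+1$, and the effective speed of every plane is $1$. Still, large holes close strictly faster than this law predicts.

\medskip
\noindent(d) \emph{Doubling of variables at two scales}, Lemma \ref{lem:double}. For fronts with unrelated periods $\ep$ and $\ep'$, it produces contact points where the slopes match after rescaling by $\sqrt\ep$ and $\sqrt{\ep'}$. This replaces a comparison principle for a limit equation.

\medskip
\noindent\textbf{Outline.} Section \ref{sec:ass} contains the assumptions and basic facts about weak fronts. The effective velocities and the main results are presented in Section \ref{sec:res}. We solve the cell problems in Section \ref{sec:cell} and prove convergence in Section \ref{sec:conv}. Section \ref{sec:ex} treats quasilinear laws, including \eqref{example}.

\section{Curvature flows in periodic media}\label{sec:ass}

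We first fix some notation. For a unit vector $n$, let $\Sy_n$ be the space of symmetric matrices with $X=P_nXP_n$, with operator norm $|X|$. We call $n$ \emph{rational} if $n\in\R\Z^d$, and \emph{irrational} otherwise. The time slices of $E\subset\R^d\times[0,\infty)$ are denoted $E(t)$. The \emph{upper limit} of sets $E_k$ is the closed set of all cluster points of sequences $q_k\in E_k$. The value of $C$ is allowed to vary.

\subsection{Assumptions}
\begin{itemize}
\item[(A1)] $G(X,n,y)$ is continuous for $|n|=1$, $X\in\Sy_n$, $y\in\R^d$, and $\Z^d$-periodic in $y$.
\smallskip
\item[(A2)] There are $0<\lambda\le\Lambda$ such that for $0\le Y\in\Sy_n$,
$$\lambda\tr Y\le G(X+Y,n,y)-G(X,n,y)\le\Lambda\tr Y.$$
\item[(A3)] There is $K>0$ such that
$$|G(X,n,y)-G(X,n,y')|\le K(1+|X|)|y-y'|.$$
\item[(A4)] $u_0\in C(\R^d)$ has a finite limit $u_0(\infty)$ at infinity.
\end{itemize}
We write $M=\sup|G(0,\cdot,\cdot)|$.

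\begin{rem}
(a) The law \eqref{ql} satisfies (A1)--(A3) if its coefficients are continuous, periodic, and Lipschitz in $x$ uniformly in $n$, and $m$ and $a$ are positive. Assumption (A4) says that the fronts are compact.

\smallskip\noindent
(b) The complement of the moving set obeys the \emph{reflected law}
$$\widetilde G(X,n,y)=-G(-X,-n,y),$$
which also satisfies (A1)--(A3).
\end{rem}

\subsection{Solutions and subflows}
Viscosity solutions of \eqref{ls} are defined as usual, with semicontinuous envelopes of the operator at $Du=0$ \cite{CIL,Giga}. A \emph{solution with data $u_0$} is a bounded function $u$ such that $u^*$ is a subsolution, $u_*$ is a supersolution, and $u^*=u_*=u_0$ at $t=0$. Perron's method gives such solutions. Our results hold for any choice of them, so uniqueness for fixed $\ep$ is not needed.

A closed set $E\subset\R^d\times[0,\infty)$ is an \emph{$\ep$-subflow} of $G$ if $1_E$ is a subsolution of \eqref{ls}. Where $D\phi\neq0$, the \emph{data} of a function $\phi\in C^{2,1}$ are
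$$V=\frac{\phi_t}{|D\phi|},\qquad X=\frac{P_nD^2\phi\,P_n}{|D\phi|},\qquad n=-\frac{D\phi}{|D\phi|}.$$
If $E$ is an $\ep$-subflow and $\phi|_E$ has a local minimum at $(x,t)$ with $t>0$, then
\begin{equation}\label{sub}
V\le G(X,n,x/\ep)\ \text{ if }D\phi\ne0,\qquad \phi_t\le0\ \text{ if }D\phi=0\text{ and }D^2\phi=0.
\end{equation}
A minimum relative to times $t'\le t$ is enough: make it strict, add $L(t'-t)_+^2$ to $\phi$, and let $L\to\infty$.

If $u$ is a solution, then $\{u^*\ge\ell\}$ is an $\ep$-subflow of $G$, and $\{u_*\le\ell\}$ is an $\ep$-subflow of $\widetilde G$. This is the standard consequence of stability and the invariance of \eqref{ls} under increasing changes of $u$ \cite{BSS,Giga}.

\begin{lem}\label{lem:nojump}
Assume (A1)--(A2), and let $C_0=4(M+\Lambda d)$. Let $E_k$ be $\ep_k$-subflows with upper limit $E$.
\begin{itemize}
\item[(a)] If $t>0$ and $x\in E(t)$, then $\dist(x,E(t'))\to0$ as $t'\uparrow t$.
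\item[(b)] Let $|e|=1$ and $0<r\le1$. If $e\cdot(x-\hat x)\le0$ on $E(t_0)\cap B_{3r}(\hat x)$, then $e\cdot(x-\hat x)\le C_0(t-t_0)/r$ on $E(t)\cap B_r(\hat x)$ for $t\ge t_0$.
\item[(c)] If all $E_k(0)$ lie in a closed set $A$, then so does $E(0)$. If $A$ is bounded, then the $E_k$ are uniformly bounded on bounded time intervals. If $E(0)$ is empty, then so is $E$.
\end{itemize}
\end{lem}

\begin{proof}
We claim that if $r\le1$ and $E_k(t_0)\cap B_r(x_0)=\emptyset$, then
\begin{equation}\label{ball}
\phi(x,t):=|x-x_0|^4+C_0r^2(t-t_0)-r^4\ge0\quad\text{on }E_k\cap\{t\ge t_0\}.
\end{equation}
Otherwise $\phi$ has a negative minimum on some $E_k\cap\{t_0\le t\le t_1\}$, at a point where $t>t_0$ and $s=|x-x_0|<r$. By \eqref{sub}, $s\ne0$ and $C_0r^2/(4s^3)\le M+\Lambda(d-1)/s$, which is false. Taking limits with slightly smaller balls, we see that the claim also holds for $E$.

Parts (a) and (c) follow directly. In (b), suppose $h=e\cdot(x-\hat x)>0$ and take $x_0=x+(r-h)e$. Then $r^4-C_0r^2(t-t_0)\le(r-h)^4\le r^4-r^3h$.
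\end{proof}

\section{Effective velocities and main results}\label{sec:res}

The effective velocities come from two cell problems. The first averages the medium along a hyperplane. The second averages across the layers parallel to a rational hyperplane.

\subsection{Averaging along hyperplanes}
For $X\in\Sy_n$, $y\in\R^d$, and $\mu>0$, consider
\begin{equation}\label{disc}
\mu v(z)=G(X+D^2v(z),n,y+z),\qquad z\in n^\perp.
\end{equation}
Let $\T_{n,y}$ be the closure of $y+n^\perp$ in $\T^d=\R^d/\Z^d$. If $n$ is irrational, then $\T_{n,y}=\T^d$. If $e$ is rational, then $e\cdot\Z^d=\varpi\Z$ for some $\varpi=\varpi(e)>0$, and $\T_{e,y}$ depends only on $e\cdot y$ modulo $\varpi$.

\begin{prop}\label{prop:cell}
Assume (A1)--(A3). Then \eqref{disc} has a unique bounded solution $v^y_\mu$, and the following hold.
\begin{itemize}
\item[(a)] As $\mu\to0$, $g_\mu(y):=\mu v^y_\mu(0)$ converges to a limit $\bG(X,n,y)$. On each $\T_{n,y}$, the convergence is uniform and the limit is constant.
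\item[(b)] $\bG$ satisfies (A2), and $|\bG(0,n,y)|\le M$.
\item[(c)] For rational $e$, the function $G_e(X,\sigma):=\bG(X,e,\sigma e)$ is $\varpi$-periodic and Lipschitz in $\sigma$, uniformly for bounded $X$.
\end{itemize}
\end{prop}

For irrational $n$ we simply write $\bG(X,n)$.

\subsection{Averaging across layers}
Let $e$ be rational. To a slope $p\in e^\perp$ we associate the point $\zeta=p/(\sqrt\ep+|p|)$ of the ball $\mathbb B_e=\{\zeta\in e^\perp:|\zeta|\le1\}$. Slopes much smaller than $\sqrt\ep$ lie near the centre, and slopes much larger than $\sqrt\ep$ lie near the boundary. For $\zeta\in\mathbb B_e$, the second cell problem is
\begin{equation}\label{meso}
w_\tau=G_e\big(D^2w,\ \zeta\cdot z+\theta w\big),\qquad (z,\tau)\in e^\perp\times\R,\qquad\theta=(1-|\zeta|)^2.
\end{equation}
A \emph{wave of speed $H$} is a $C^{2,1}$ solution for which $w-H\tau$ and $D^2w$ are bounded.

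\begin{prop}\label{prop:wave}
Assume (A1)--(A3), $e$ is rational, and $\zeta\in\mathbb B_e$. Then \eqref{meso} has a wave, and all its waves have the same speed $H_e(\zeta)$.
\end{prop}

The number $H_e(0)$ is the effective speed of a plane with normal $e$. Changing the signs of $v$ and $w$, we find that the reflected law has the effective velocities
\begin{equation}\label{refl}
\overline{\widetilde G}(-X,-n,y)=-\bG(X,n,y),\qquad\widetilde H_{-e}(-\zeta)=-H_e(\zeta).
\end{equation}

\subsection{Convergence and properties of the limit}
The first theorem is the main result of the paper.

\begin{thm}[Homogenization]\label{thm:main}
Assume (A1)--(A4), and let $u^\ep$ be solutions of \eqref{ls} with data $u_0$. Then there is a continuous function $u$ such that
$$u^\ep\to u\quad\text{locally uniformly in }\R^d\times[0,\infty)\quad\text{as }\ep\to0.$$
\end{thm}

It is the case $G'=G$, $v^\ep=u^\ep$ of the next result. Here $\limsup^*$ and $\liminf_*$ are the half-relaxed limits as $\ep\to0$ \cite[Section 6]{CIL}.

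\begin{thm}[Comparison of media]\label{thm:comp}
Assume $G,G'$ satisfy (A1)--(A3), $u_0\le v_0$ satisfy (A4), and
$$\bG(\cdot,n)\le\overline{G'}(\cdot,n)\ \text{ for irrational }n,\qquad H_e\le H'_e\ \text{ for rational }e.$$
Let $u^\ep$ and $v^\ep$ be solutions for $(G,u_0)$ and $(G',v_0)$. Then $\limsup^*u^\ep\le\liminf_*v^\ep$. In particular, the limit in Theorem \ref{thm:main} depends only on $u_0$, on $\bG$ at irrational normals, and on the functions $H_e$.
\end{thm}

The effective velocities constrain the limit in the following way.

\begin{prop}\label{prop:limit}
Assume (A1)--(A4), and let $u$ be the limit in Theorem \ref{thm:main}.
\begin{itemize}
\item[(a)] If $u-\phi$ has a local maximum (minimum) at a positive time, and there $\phi$ has data $(V,X,n)$ with $n$ irrational, then $V\le\bG(X,n)$ (respectively $V\ge\bG(X,n)$).
\item[(b)] Let $e$ be rational and $\zeta\in\mathbb B_e$. If $\ell>u_0(\infty)$ and $e\cdot x\le b$ on $\{u_0\ge\ell\}$, then $e\cdot x\le b+tH_e(\zeta)$ on $\{u>\ell\}$. If $\ell<u_0(\infty)$ and $e\cdot x\ge b$ on $\{u_0\le\ell\}$, then $e\cdot x\ge b+tH_e(\zeta)$ on $\{u<\ell\}$.
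\end{itemize}
\end{prop}

The last result shows that $\bG$ and the speeds of planes do not determine the limit.

\begin{thm}[Failure of the averaged law]\label{thm:ex}
For the law \eqref{example}, $\bG(X,n)=\tr X+1$ for all irrational $n$, and $H_e(0)=1$ for all rational $e$. However, $H_{e_d}(\zeta)>1$ for some $\zeta$. If $u_0(x)=\min\{|x|,R+1\}$ and $R$ is large, then the limit $u$ is not the level set solution of $V=\tr X+1$.
\end{thm}

\begin{rem}
(a) The theorems hold through singularities and do not require that level sets have empty interior.

\smallskip\noindent
(b) Compactness of the fronts is used in the proof, while the unforced results of \cite{Mo} allow uniformly continuous data. We obtain no rate of convergence.
\end{rem}

\section{Proofs for the cell problems}\label{sec:cell}

\subsection{Hyperplanes -- the proof of Proposition \ref{prop:cell}}
The cell problem \eqref{disc} is the one used in \cite{Mo}, where its convergence is derived from the homogenization theory of \cite{CSW}. We give a direct proof, based like \cite{CSW} on the density of contact sets. We need the following estimate, of a type due to Ishii and Lions \cite{IL}.

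\begin{lem}\label{lem:IL}
Assume (A2)--(A3), $\varrho=|y-y'|\le\lambda/(2K)$, and $A,B\in\Sy_n$ satisfy $A\xi\cdot\xi-B\eta\cdot\eta\le\alpha|\xi-\eta|^2$ for $\xi,\eta\in n^\perp$. Then $B\geq A$, and with $C=2K^2/\lambda$,
$$G(X+A,n,y)-G(X+B,n,y')\le-\tfrac\lambda2\tr(B-A)+C\alpha\varrho^2+K(1+|X|)\varrho.$$
\end{lem}

\begin{proof}
Taking $\xi=\eta$ gives $B\ge A$. Taking $\xi=(1\pm s)\eta$ with $0\leq s\le1$ gives $s|A|\le\alpha s^2+\tr(B-A)$. The left hand side of the claim is at most $-\lambda\tr(B-A)+K(1+|X|+|A|)\varrho$. Now take $s=2K\varrho/\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cell}]
1) \textit{The discounted problem.} By Lemma \ref{lem:IL} and doubling of variables with the penalty $\frac\alpha2|z-z'|^2+\kappa|z|^2$ \cite[Section 3]{CIL}, comparison holds for \eqref{disc} between subsolutions bounded above and supersolutions bounded below. Perron's method then gives $v^y_\mu$, and $|g_\mu|\le M_X:=\sup|G(X,n,\cdot)|$. By uniqueness and stability, $g_\mu$ is periodic and continuous, and $\mu v_\mu^y(z)=g_\mu(y+z)$. By comparison, $g_\mu$ satisfies (A2) as a function of $X$. Hence (b) will follow from (a).

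The function $z\mapsto g_\mu(y+z/\sqrt\mu)$ is bounded by $M_X$ and satisfies both Pucci inequalities with right hand sides bounded by $2M_X$. The Krylov--Safonov estimate \cite[Proposition 4.10]{CC} gives $\gamma>0$ such that
\begin{equation}\label{KS}
|g_\mu(y+z)-g_\mu(y)|\le CM_X(\sqrt\mu\,|z|)^\gamma\qquad\text{for }z\in n^\perp.
\end{equation}

2) \textit{Peaks and pits.} A \emph{peak of level $c$ at $y$} is an upper semicontinuous function $w:n^\perp\to[-\infty,0]$ such that $w(0)=0$ and $G(X+D^2w,n,y+z)\ge c$ in the viscosity sense. Then $w+c/\mu$ is a subsolution of \eqref{disc}, so
\begin{equation}\label{peak}
c\le g_\mu(y)\qquad\text{for all }\mu>0.
\end{equation}
\emph{Pits} are defined symmetrically, as nonnegative supersolutions vanishing at $0$. Fix $\T=\T_{n,y_0}$. Let $c^+$ be the supremum of the levels of peaks at points of $\T$, and $c^-$ the infimum of the levels of pits. We claim that $c^+\le c^-$.

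Let $w$ be a peak of level $c$ at $y\in\T$, and let $\eta>0$. Let $\Gamma_L$ be the set of maximum points of the functions $w-\frac\eta2|\cdot-a|^2$ for $a\in n^\perp$, $|a|\le L$. Then $\Gamma_L\subset\overline B_{2L}$, and
\begin{equation}\label{ABP}
|\Gamma_L|\ge c_\eta L^{d-1},\qquad c_\eta>0\text{ independent of }L.
\end{equation}
This is the Aleksandrov--Bakelman--Pucci measure estimate. Indeed, the sup-convolutions $w^j$ of $w$ satisfy the same Pucci inequality as $w$. So $-C\le D^2w^j\le\eta$ a.e. on their contact sets, and the area formula for the map $z\mapsto a=z-Dw^j(z)/\eta$ gives \eqref{ABP} for these sets. They lie in $\overline B_{2L}$, and their upper limit lies in $\Gamma_L$.

Let $z_0\in\Gamma_L$. After recentring at $z_0$ and subtracting its maximum, the corresponding function $w-\frac\eta2|\cdot-a|^2$ is a peak of level $c-\Lambda d\eta$ at $y+z_0$. By \eqref{peak}, the closed set
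$$\mathcal A=\{y'\in\T: g_\mu(y')\ge c-\Lambda d\eta\ \text{ for all }\mu\}$$
contains $y+\Gamma_L$ for every $L$. By Weyl's theorem, $y+n^\perp$ is equidistributed in $\T$, so \eqref{ABP} shows that $\mathcal A$ has positive Haar measure. In the same way, a pit of level $c'$ gives a set $\mathcal A'$ of positive measure on which $g_\mu\le c'+\Lambda d\eta$ for all $\mu$. The translations by $n^\perp$ act ergodically on $\T$, so there are $y'\in\mathcal A$ and $z\in n^\perp$ with $y'+z\in\mathcal A'$. Letting $\mu\to0$ in \eqref{KS}, we get $c\le c'+2\Lambda d\eta$. The claim follows.

3) \textit{Proof of (a).} Let $y_\mu$ maximize $g_\mu$ on $\T$, and take any sequence $\mu\to0$ along which $y_\mu\to y$ and $g_\mu(y_\mu)\to c$. The functions $w_\mu=v_\mu^{y_\mu}-v_\mu^{y_\mu}(0)$ are nonpositive, vanish at $0$, and solve
$$G(X+D^2w_\mu,n,y_\mu+z)=g_\mu(y_\mu+z).$$
By \eqref{KS}, their upper half-relaxed limit is a peak of level $c$ at $y$. Hence $\limsup\max_\T g_\mu\le c^+$. Similarly $\liminf\min_\T g_\mu\ge c^-$, and step 2 gives (a).

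4) \textit{Proof of (c).} Let $n=e$ be rational and $X$ bounded. Then $v=v^y_\mu$ is periodic with respect to the lattice $\Z^d\cap e^\perp$, which has rank $d-1$. The Harnack inequality \cite[Theorem 4.3]{CC} for $v-\min v$ bounds $\osc v$ independently of $\mu$ and $y$.

To get a Lipschitz bound, let $\omega(s)=s-s^{3/2}$, let $s_0$ be small, and take $L\ge1$ with $L\omega(s_0)\ge\osc v$. Suppose $v(z)-v(z')-L\omega(|z-z'|)$ has a positive maximum on $\{|z-z'|\le s_0\}$. There $s=|z-z'|\in(0,s_0)$. The theorem of sums \cite[Theorem 3.2]{CIL} gives matrices $A,B$ as in Lemma \ref{lem:IL}, with $\alpha=2L/s$ and $\tr(B-A)\ge Ls^{-1/2}$. Thus
$$-2M_X\le-\tfrac\lambda2Ls^{-1/2}+CLs,$$
which is false for small $s_0$. So $v$ is $L$-Lipschitz, uniformly in $\mu$ and $y$.

Finally let $\varrho=|y-y'|>0$ be small, and maximize $v^y_\mu(z)-v^{y'}_\mu(z')-|z-z'|^2/(2\varrho)$. At the maximum $|z-z'|\le L\varrho$, and Lemma \ref{lem:IL} with $\alpha=3/\varrho$ gives $g_\mu(y+z)-g_\mu(y'+z')\le C\varrho$. We conclude by (a).
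\end{proof}

\subsection{Layers -- the proof of Proposition \ref{prop:wave}}
The two-step averaging near a rational direction goes back to \cite{FK,Mo}, where it corresponds to $|\zeta|=1$. Waves for semilinear equations with periodic dependence on the unknown are used in \cite{CDN}.

If $\zeta=0$, we solve $w'=G_e(0,w)$. If $G_e(0,\cdot)$ has a zero, there is a constant solution and $H=0$. Otherwise $H$ is the harmonic mean of $G_e(0,\cdot)$.

If $\zeta\ne0$, define $Q(r,\sigma)$ by $G_e(Q\,\zeta\otimes\zeta,\sigma)=r$. Then $Q$ is continuous, $\varpi$-periodic in $\sigma$, and increasing and bi-Lipschitz in $r$. Moreover, $Q(-M,\cdot)\le0\le Q(M,\cdot)$. The function $w=H\tau+W(\zeta\cdot z+\theta H\tau)$ is a wave if $W$ is $\varpi$-periodic and
\begin{equation}\label{ode}
W''(\xi)=Q\big(H(1+\theta W'(\xi)),\ \xi+\theta W(\xi)\big).
\end{equation}

Given a continuous periodic $\hat W$ and $\hat H\in[-M,M]$, put $q(r,\xi)=Q(r,\xi+\theta\hat W(\xi))$. There is a unique periodic function $r$ with values in $[-M,M]$ such that
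$$r'=\theta\hat H\,q(r,\xi),\qquad\int_0^\varpi q(r(\xi),\xi)\,d\xi=0.$$
If $\theta\hat H=0$, then $r$ is the constant determined by the second condition. Otherwise the forward or the backward period map is a contraction of $[-M,M]$, and the second condition follows from the first. These functions $r$ are uniformly Lipschitz, so by uniqueness they depend continuously on $(\hat W,\hat H)$.

Let $H$ be the mean of $r$, and let $W$ be the periodic function with $W''=q(r,\xi)$ and $W(0)=0$. The map $(\hat W,\hat H)\mapsto(W,H)$ is continuous and has relatively compact range, so it has a fixed point by Schauder's theorem. At the fixed point $r'=\theta HW''$, and hence $r=H(1+\theta W')$. This is \eqref{ode}. For later use we record that
\begin{equation}\label{Wbd}
W(0)=0,\qquad|W''|\le\frac{2M}{\lambda|\zeta|^2}.
\end{equation}

Uniqueness of the speed follows from the next lemma, which completes the proof.

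\begin{lem}\label{lem:speed}
Assume (A1)--(A3), and let \eqref{meso} have a wave of speed $H$. Let $\sigma\in\R$, and let $w:e^\perp\times(-\infty,0]\to[-\infty,\infty)$ be an upper semicontinuous subsolution of
\begin{equation}\label{meso2}
w_\tau=G_e(D^2w,\ \sigma+\zeta\cdot z+\theta w).
\end{equation}
If $w\le s\tau+C_1$ and $w(0,0)>-\infty$, then $s\le H$.
\end{lem}

\begin{proof}
A translation in $z$, or in $w$ if $\zeta=0$, turns the wave into a wave for \eqref{meso2}. It remains a wave if we add a multiple of $\varpi/\theta$, or any constant if $\theta=0$. So for each $R>0$ there is a wave $\omega$ with $\omega\ge w$ at $\tau=-R$ and $\omega(0,0)\le(H-s)R+C$, where $C$ is independent of $R$. It is enough to show that $w\le\omega$ for $-R\le\tau\le0$, and then let $R\to\infty$.

Let $L-1$ be a Lipschitz constant of $G_e(X,\cdot)$ for $|X|\le\sup|D^2\omega|$. If $w>\omega$ somewhere, then for small $\kappa>0$ the maximum of $e^{-L(\tau+R)}(w-\omega)-\kappa|z|^2$ exceeds a fixed $m_0>0$. It is attained where $\tau>-R$, and there
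$$\omega_\tau+L(w-\omega)\le\omega_\tau+2\Lambda d\kappa e^{LR}+(L-1)(w-\omega).$$
Thus $m_0\le2\Lambda d\kappa e^{LR}$, which is false for small $\kappa$.
\end{proof}

\section{Proofs of the convergence results}\label{sec:conv}

In this section all laws satisfy (A1)--(A3). We first derive velocity bounds at contact points by blow-up. Then we use them to show that limits of disjoint subflows stay disjoint.

\subsection{Velocity bounds at contact points}
Let $E_k$ be $\ep_k$-subflows of $G$, where $\ep_k\to0$, and let $E$ be their upper limit. For points $(x_k,t_k)\in E_k$ with $t_k/\ep_k^2\to\infty$, put
$$Z_k(R)=\{|x-x_k|\le R\ep_k,\ -R\ep_k^2\le t-t_k\le0\}.$$
We say that these points \emph{carry} $(V,X,n)$, where $X\in\Sy_n$, if there are unit vectors $n_k\to n$ such that for every $R$, uniformly on $E_k\cap Z_k(R)$,
\begin{equation}\label{carry}
n_k\cdot(x-x_k)\le V(t-t_k)+\tfrac12X(x-x_k)\cdot(x-x_k)+o(\ep_k^2).
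\end{equation}
Let $\mathcal J$ be the set of triples carried by some points along some subsequence.

\begin{lem}\label{lem:micro}
\begin{itemize}
\item[(a)] Assume that for every $R$, the minimum of $\phi_k$ on $E_k\cap Z_k(R)$ is attained at $(x_k,t_k)$ when $k$ is large. Assume also that $(D\phi_k,D^2\phi_k,\partial_t\phi_k)$ converges uniformly on $Z_k(R)$ to a constant $(p,A,b)$ with $p\ne0$. Then the points carry the limit of the data of $\phi_k$.
\item[(b)] $\mathcal J$ is closed. It contains the data of $\phi\in C^{2,1}$ at any local minimum of $\phi|_E$ where $t>0$ and $D\phi\ne0$.
\item[(c)] If the points carry $(V,X,n)$ and $x_k/\ep_k\to y$ in $\T^d$, then $V\le\bG(X,n,y)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $n_k$ be the normal of $\phi_k$ at $(x_k,t_k)$. Taylor's formula gives \eqref{carry} with $A/|p|$ in place of $X$. Where $n_k\cdot(x-x_k)\ge-\ep_k^{3/2}$, we therefore have $n\cdot(x-x_k)=o(\ep_k)$, and $A$ can be replaced by $P_nAP_n$. Elsewhere \eqref{carry} is trivial.

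(b) On $Z_k(R)$, a change of size $o(1)$ in $(V,X)$ changes \eqref{carry} by $o(\ep_k^2)$. So closedness follows by a diagonal argument. For the second claim, make the minimum strict by adding a quartic term. Along a subsequence, the minimum points of $\phi$ on $E_k$ in a fixed neighbourhood then converge to the given point, and (a) applies.

(c) Take rotations $O_k\to I$ with $O_kn=n_k$, and introduce coordinates $(z,h,\tau)\in n^\perp\times\R\times(-\infty,0]$ by
$$x=x_k+\ep_kO_kz+\ep_k^2h\,n_k,\qquad t=t_k+\ep_k^2\tau.$$
Let $\hat E_k$ be $E_k\cap\{t\le t_k\}$ in these coordinates, and let $\hat E$ be the upper limit. Then $0\in\hat E\subset\{h\le V\tau+\frac12Xz\cdot z\}$. For $\eta>0$ define, with $\max\emptyset=-\infty$,
$$w(z)=\max\{h-(V-\eta)\tau-\tfrac12Xz\cdot z:\ (z,h,\tau)\in\hat E\}.$$
The expression being maximized is at most $\eta\tau$, so its superlevel sets are compact for bounded $z$. Hence $w$ is upper semicontinuous, $w\le0$, and $w(0)=0$.

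Let $w-\psi$ have a strict local maximum at $z_1$, and let $w(z_1)$ be attained at $(z_1,h_1,\tau_1)$. This point is a strict local minimum on $\hat E$ of
$$\chi=\psi(z)+\tfrac12Xz\cdot z+(V-\eta)\tau+(\tau-\tau_1)^2-h.$$
Along a subsequence it is a limit of local minima of $\chi$ on $\hat E_k$. At these points, the data of $\ep_k^2\chi$ in the variables $(x,t)$ converge to $(V-\eta,X+D^2\psi(z_1),n)$, and $x/\ep_k\to y+z_1$ in $\T^d$. By \eqref{sub},
$$V-\eta\le G(X+D^2\psi(z_1),n,y+z_1).$$
So $w$ is a peak of level $V-\eta$ at $y$, and we conclude by \eqref{peak}.
\end{proof}

Next we consider almost flat contacts with an almost rational normal.

\begin{lem}\label{lem:meso}
Let $e$ be rational, $s\in\R$, $(x_k,t_k)\in E_k$, $t_k/\ep_k\to\infty$, $e^\perp\ni p_k\to0$, and $\gamma_k\to0$. Assume that for every $R$ and all large $k$,
\begin{equation}\label{flat}
e\cdot(x-x_k)\le s(t-t_k)+p_k\cdot(x-x_k)+\gamma_k|x-x_k|^2
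\end{equation}
for $(x,t)\in E_k$ with $|x-x_k|\le R\sqrt{\ep_k}$ and $-R\ep_k\le t-t_k\le0$. If $\zeta_k:=p_k/(\sqrt{\ep_k}+|p_k|)\to\zeta$, then $s\le H_e(\zeta)$.
\end{lem}

\begin{proof}
We may assume that $e\cdot x_k/\ep_k\to\sigma$ modulo $\varpi$. Let $l_k=\ep_k/(\sqrt{\ep_k}+|p_k|)$, so that $l_k\le\sqrt{\ep_k}$ and $\ep_k/l_k\to0$. We now use the coordinates
$$x=x_k+l_kz+(l_k\,p_k\cdot z+l_k^2h)e,\qquad t=t_k+l_k^2\tau,\qquad z\in e^\perp,\ \tau\le0.$$
They are chosen so that
\begin{equation}\label{phase}
e\cdot(x-x_k)/\ep_k=\zeta_k\cdot z+(1-|\zeta_k|)^2h.
\end{equation}
Let $\hat E_k$ be $E_k\cap\{t\le t_k,\ |e\cdot(x-x_k)|\le\sqrt{\ep_k}\}$ in these coordinates, and let $\hat E$ be the upper limit. By \eqref{flat}, $h\le s\tau+o(1)$ on $\hat E_k$ for bounded $(z,\tau)$. Hence
$$w(z,\tau)=\max\{h:(z,h,\tau)\in\hat E\}$$
is upper semicontinuous, $w\le s\tau$, and $w(0,0)=0$. By Lemma \ref{lem:speed}, it is enough to show that $w$ is a subsolution of \eqref{meso2}.

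Let $w-\psi$ have a strict maximum at $(z_1,\tau_1)$ on a compact neighbourhood $\mathcal N$ in $\{\tau\le0\}$. Minimize $\psi(z,\tau)-h$ over the points of $\hat E_k$ with $(z,\tau)\in\mathcal N$. Since $h$ is bounded above there, the minimum points converge along a subsequence to $(z_1,w(z_1,\tau_1),\tau_1)$. In the original variables we have minimized
$$\phi_k=l_k^2\,\psi\Big(\frac{P_e(x-x_k)}{l_k},\frac{t-t_k}{l_k^2}\Big)+(p_k-e)\cdot(x-x_k).$$
As $\ep_k/l_k\to0$, Lemma \ref{lem:micro}(a) applies at the minimum points. They carry $(\psi_\tau,D^2\psi,e)$, evaluated at $(z_1,\tau_1)$. By Lemma \ref{lem:micro}(c) and \eqref{phase},
$$\psi_\tau\le G_e\big(D^2\psi,\ \sigma+\zeta\cdot z_1+\theta w(z_1,\tau_1)\big).\qedhere$$
\end{proof}

\subsection{Intermezzo on doubling of variables}
To use Lemma \ref{lem:meso} for two fronts with different periods, we need contact points with opposite values of $\zeta$. The usual doubling of variables gives opposite values of $p$. The next lemma makes the correction, with no condition on the ratio of the scales.

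\begin{lem}\label{lem:double}
For $r,R,\eta>0$ and $N\ge3$ there is $\delta_0>0$ with the following property. Let $0<\delta_1,\delta_2\le\delta_0$. Let $a_1,a_2:\R^{d-1}\to[-\infty,N]$ be upper semicontinuous and equal to $-\infty$ outside $\overline B_R$. Assume $a_i(z_i^0)\ge3$ at points with $|z_1^0-z_2^0|\le r$. Then there are $z_i,p_i\in\R^{d-1}$ such that $|z_1-z_2|\le6r$, $a_i(z_i)\ge2$, $|p_i|\le2N/r$, and
\begin{gather}
a_i(z)\le a_i(z_i)+p_i\cdot(z-z_i)+Nr^{-2}|z-z_i|^2\quad\text{for all }z,\label{parab}\\
\Big|\frac{p_1}{\delta_1+|p_1|}+\frac{p_2}{\delta_2+|p_2|}\Big|\le2\eta.\label{match}
\end{gather}
\end{lem}

\begin{proof}
The sup-convolutions $b_i(\xi)=\max_z\{a_i(z)-Nr^{-2}|z-\xi|^2\}$ are continuous. Where $b_i(\xi)\ge2$, the maximizers lie within distance $r$ of $\xi$. So for $2\le\ell\le3$, the sets $\{b_i\ge\ell\}$ are nonempty compact subsets of $\overline B_{R+r}$.

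1) \textit{A narrow band of levels.} Put $h_i=2r\delta_i/\eta$. If $\delta_0$ is small, there is $\ell_i\in[2,3-h_i]$ such that
\begin{equation}\label{band}
\text{each point of }\{b_i\ge\ell_i\}\text{ is within distance }r\text{ of }\{b_i\ge\ell_i+h_i\}.
\end{equation}
Otherwise the levels $2,2+h_i,2+2h_i,\dots$ would give $\lfloor1/h_i\rfloor$ points of $\overline B_{R+r}$ at mutual distances greater than $r$. Choose nondecreasing functions $\rho_i\in C^1(\R)$ with $\rho_i(\ell_i)=0$, $\rho_i=r$ on $[\ell_i+h_i,\infty)$, and $\delta_i\rho_i'\le\eta$.

2) \textit{Doubling.} Let $Lr^2=N/\delta_1+N/\delta_2$, write $b_i=b_i(\xi_i)$, and maximize
$$J(\xi_1,\xi_2)=\frac{b_1}{\delta_1}+\frac{b_2}{\delta_2}-L\Big(|\xi_1-\xi_2|-r-\rho_1(b_1)-\rho_2(b_2)\Big)_+^2$$
over $\{b_1\ge\ell_1\}\times\{b_2\ge\ell_2\}$. Since $J(z_1^0,z_2^0)>0$, a maximum point satisfies $|\xi_1-\xi_2|\le4r$. It also satisfies $b_i(\xi_i)>\ell_i$. Indeed, if $b_i(\xi_i)=\ell_i$, we can move $\xi_i$ by at most $r$ as in \eqref{band}. This increases $b_i$ and raises $\rho_i(b_i)$ from $0$ to $r$, so it increases $J$.

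3) \textit{The slopes.} Let $z_i$ be a maximizer in the definition of $b_i(\xi_i)$, and let $p_i=2Nr^{-2}(z_i-\xi_i)$. All claims except \eqref{match} are then immediate. The paraboloid $a_i(z_i)-Nr^{-2}|z_i-\cdot|^2$ touches $b_i$ from below at $\xi_i$ with gradient $p_i$. Since $J$ is increasing in the values $b_i$, it still has a local maximum at $(\xi_1,\xi_2)$ when the $b_i$ are replaced by these paraboloids. Differentiating, we find $\kappa\ge0$ and a unit vector $\nu$ such that
$$p_1(\delta_1^{-1}+\kappa\rho_1')=\kappa\nu=-p_2(\delta_2^{-1}+\kappa\rho_2').$$
Therefore
$$\frac{p_i}{\delta_i+|p_i|}=\pm\frac{\kappa\nu}{1+\kappa+\kappa\delta_i\rho_i'},$$
with opposite signs for $i=1,2$. This vector is within $\delta_i\rho_i'\le\eta$ of $\pm\kappa\nu/(1+\kappa)$, and \eqref{match} follows.
\end{proof}

\subsection{An avoidance principle}
In this subsection $G^1,G^2$ are two laws such that
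\begin{equation}\label{opp}
\overline{G^1}(X,n)+\overline{G^2}(-X,-n)\le0,\qquad H^1_e(\zeta)+H^2_{-e}(-\zeta)\le0,
\end{equation}
for all irrational $n$, $X\in\Sy_n$, rational $e$, and $\zeta\in\mathbb B_e$. For $i=1,2$, $E^i_k$ are $\ep_k^i$-subflows of $G^i$, where $\ep^i_k\to0$, and $E^i$ is their upper limit. The two sequences of periods are unrelated. We assume that the $E^1_k$ are uniformly bounded on bounded time intervals.

We first show that two opposite facets cannot approach each other.

\begin{lem}\label{lem:facet}
Let $e$ be rational, $e^1=e$, $e^2=-e$, and $\hat x_i\in E^i(t_0)$. Assume there is $r_0\in(0,1]$ such that
\begin{equation}\label{F}
\sum_{i}e^i\cdot(x_i-\hat x_i)\le0\quad\text{if }x_i\in E^i(t_0)\text{ and }|(x_1-\hat x_1)-(x_2-\hat x_2)|<r_0.
\end{equation}
If $T_j\downarrow0$ and $E^i(t_0+T_j)\ni x_i^j\to\hat x_i$, then
$$\limsup_{j\to\infty}\frac1{T_j}\sum_ie^i\cdot(x^j_i-\hat x_i)\le0.$$
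\end{lem}

\begin{proof}
We only use Lemmas \ref{lem:nojump} and \ref{lem:meso}, whose conclusions are not affected by translations. So we translate each family and take $\hat x_1=\hat x_2=0$ and $t_0=0$. Let $r=r_0/12$.

1) \textit{Flatness.} Suppose $\bar x_i\in E^i(0)$, $|\bar x_1-\bar x_2|\le8r$, and $e^i\cdot\bar x_i\ge0$ for $i=1,2$. By \eqref{F}, $e\cdot\bar x_i=0$. Using \eqref{F} again with one point fixed, we get $e^i\cdot x\le0$ on $E^i(0)\cap B_{3r}(\bar x_i)$. By Lemma \ref{lem:nojump}(b),
\begin{equation}\label{lin}
e^i\cdot x\le C_0t/r\quad\text{on }E^i(t)\cap B_r(\bar x_i),\quad t\ge0.
\end{equation}

Assume the lemma is false. By \eqref{lin} with $\bar x_i=0$, the quotients $e^i\cdot x_i^j/T_j$ converge along a subsequence to finite limits with positive sum. So there are $s_1,s_2\in\R$ and $c>0$ such that, along this subsequence,
\begin{equation}\label{contra}
s_1+s_2>0,\qquad A_i(x_i^j,T_j)\ge4,\qquad\text{where }A_i(x,t):=\frac{e^i\cdot x-s_it}{cT_j}.
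\end{equation}
Put $N=4+2(C_0/r+|s_1|+|s_2|)/c$.

2) \textit{Localization.} Call a pair of points $(x_1,t_1),(x_2,t_2)$ \emph{$j$-admissible} if
$$0\le t_i\le2T_j,\qquad|e\cdot x_i|\le r,\qquad|P_e(x_1-x_2)|\le6r,\qquad A_i(x_i,t_i)\ge2.$$
We claim that for large $j$ there is $\tau_j>0$ such that all $j$-admissible pairs in $E^1\times E^2$ satisfy
\begin{equation}\label{inside}
t_i>\tau_j,\qquad|e\cdot x_i|<r/2,\qquad A_i(x_i,t_i)<N-1.
\end{equation}
A sequence of such pairs with $j\to\infty$ is bounded, and its cluster points $(\bar x_1,0),(\bar x_2,0)$ are as in step 1. So for large $j$, \eqref{lin} gives
$$2cT_j+s_it_i\le e^i\cdot x_i\le C_0t_i/r.$$
This implies $t_i>0$ and the last two inequalities in \eqref{inside}. We get $\tau_j$ by compactness.

Fix a large $j$. By the definition of the upper limit, \eqref{inside} also holds for all $j$-admissible pairs in $E^1_{k_1}\times E^2_{k_2}$ when $k_1,k_2$ are large. By \eqref{contra}, we can choose such indices $k_i=k_i(j)$ so that some $j$-admissible pair has $A_i\ge3$ and $|P_e(x_1-x_2)|\le r$. Fix $R$, independent of $j$, such that $|x|\le R-7r$ on $E^1_k\cap\{t\le2T_j\}$ for all $k$. We take the $k_i$ so large that $\ep_i:=\ep^i_{k_i}$ satisfies
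$$\ep_i\le\tau_j/j,\qquad\delta_i:=\frac{\sqrt{\ep_i}}{cT_j}\le\delta_0,$$
where $\delta_0$ is given by Lemma \ref{lem:double} for $r$, $R$, $N$, and $\eta=1/j$.

3) \textit{Contact points.} For $z\in e^\perp$ with $|z|\le R$, let $a_i(z)$ be the minimum of $N$ and
$$\max\{A_i(x,t):\ (x,t)\in E^i_{k_i},\ P_ex=z,\ |e\cdot x|\le r,\ 0\le t\le2T_j\}.$$
Let $a_i=-\infty$ for $|z|>R$. Lemma \ref{lem:double} gives $z_i$ and $p_i$. The maximizers $(x_i,t_i)$ over $z_i$ form a $j$-admissible pair, so they satisfy \eqref{inside}. Hence there is $r_1\in(0,r/2)$, depending only on $r$ and $N$, such that the right hand side of \eqref{parab} is less than $N$ for $|z-z_i|\le r_1$. Multiplying \eqref{parab} by $cT_j$, we find that
$$e^i\cdot(x-x_i)\le s_i(t-t_i)+cT_j\,p_i\cdot(x-x_i)+cT_jNr^{-2}|x-x_i|^2$$
for all $(x,t)\in E^i_{k_i}$ with $|x-x_i|\le r_1$ and $0\le t\le t_i$.

Now let $j\to\infty$. Then $\ep_i\to0$, $t_i/\ep_i\to\infty$, $cT_jp_i\to0$, and
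$$\frac{cT_jp_i}{\sqrt{\ep_i}+cT_j|p_i|}=\frac{p_i}{\delta_i+|p_i|}.$$
By \eqref{match}, these two vectors converge along a subsequence to opposite limits $\zeta$ and $-\zeta$. Lemma \ref{lem:meso} and \eqref{opp} give
$$s_1+s_2\le H^1_e(\zeta)+H^2_{-e}(-\zeta)\le0,$$
which contradicts \eqref{contra}.
\end{proof}

In the next proof we translate one set against the other. The alternative between a regular normal and a flat contact is used in this way for discontinuous level set equations in \cite{Is,Mo}. Here Baire's theorem provides a flat contact at which the distance decreases forward in time.

\begin{thm}\label{thm:avoid}
If $E^1(0)\cap E^2(0)=\emptyset$, then $E^1\cap E^2=\emptyset$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:nojump}(c), we may assume that both $E^i(0)$ are nonempty. Let
$$\Delta(z,t)=\min\{|x_2-x_1-z|:\ x_i\in E^i(t)\}\in[0,\infty].$$
This function is lower semicontinuous, and it is left continuous in $t$ by Lemma \ref{lem:nojump}(a). Suppose that $\Delta(0,\cdot)$ has a zero, and take $T$ slightly before the first one. Then there are $\beta>0$ and an open ball $B\ni0$ such that $\Delta>0$ on $B\times[0,T]$ and $\Delta(0,T)+\beta T<\Delta(0,0)$. On $B\times[0,T]$, define
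$$\Phi(z,t)=\min_{0\le t'\le t}\big(\Delta(z,t')+\beta t'\big).$$
Then $\Phi$ is Lipschitz in $z$, continuous and nonincreasing in $t$, and $\Phi(0,T)<\Phi(0,0)$.

A \emph{minimizer for $(z,t)$} is a triple $(x_1,x_2,t')$ at which the value $\Phi(z,t)$ is attained. Its \emph{direction} is $n=(x_2-x_1-z)/|x_2-x_1-z|$. If $\Phi(\cdot,t)$ is differentiable at $z$, then $D_z\Phi=-n$ for every minimizer.

\smallskip
1) \textit{A minimizer $(\hat x_1,\hat x_2,\hat t)$ with $\hat t>0$ has rational direction $n$.} As $\kappa\to0$, the function
$$\Psi=|x_2-x_1-z|+\beta t_1+\frac{(t_1-t_2)^2+(t_1-\hat t)_+^3}{\kappa}+(t_1-\hat t)^2+\sum_i|x_i-\hat x_i|^4$$
has local minima on $E^1\times E^2$ that converge to $(\hat x_1,\hat t,\hat x_2,\hat t)$. At these points,
$$D_{x_1}\Psi\to-n,\qquad D_{x_2}\Psi\to n,\qquad\Psi_{t_1}+\Psi_{t_2}\ge\beta-o(1).$$
Apply the theorem of sums \cite[Theorem 3.2]{CIL} in $\R^{d+1}\times\R^{d+1}$ to $1_{E^1}+1_{E^2}-\Psi$. It gives limiting superjets of $1_{E^i}$. Since $\Psi$ has no mixed space-time derivatives, their spatial Hessians $Y_i$ satisfy
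\begin{equation}\label{sums}
Y_1\xi\cdot\xi+Y_2\eta\cdot\eta\le C|\xi-\eta|^2+o(1)(|\xi|^2+|\eta|^2).
\end{equation}
By Lemma \ref{lem:micro}(b), the data $(V_i,X_i,n_i)$ of these jets lie in the sets $\mathcal J^i$ of the two families. By \eqref{sums}, $X_i\le C$. Lemma \ref{lem:micro}(c) and Proposition \ref{prop:cell}(b) then give $V_i\le C-\lambda|X_i|$. Together with the lower bound on $\Psi_{t_1}+\Psi_{t_2}$, this shows that $V_i$ and $X_i$ are bounded.

Take $\xi=P_{n_1}v$ and $\eta=P_{n_2}v$ in \eqref{sums}, and let $\kappa\to0$ along a subsequence. We obtain $(V_1,X_1,n)\in\mathcal J^1$ and $(V_2,X_2,-n)\in\mathcal J^2$ with $V_1+V_2\ge\beta$ and $X_2\le-X_1$. If $n$ were irrational, Lemma \ref{lem:micro}(c) and \eqref{opp} would give
$$\beta\le\overline{G^1}(X_1,n)+\overline{G^2}(-X_1,-n)\le0.$$

2) \textit{A flat contact.} Let $\mathcal K_0$ be the set of $(z,t)\in B\times(0,T)$ such that $\Phi(z,\cdot)$ takes the value $\Phi(z,t)$ only once. A continuous monotone function takes all but countably many of its values only once, so $\mathcal K_0\ne\emptyset$. Let $\mathcal K$ be the closure of $\mathcal K_0$ in $B\times(0,T)$.

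Every point $(z,t)$ of $\mathcal K_0$, and by compactness of $\mathcal K$, has a minimizer with $t'=t$. Let $\mathcal K^e$ be the relatively closed set of points of $\mathcal K$ that have such a minimizer with direction $e$. By step 1, the countably many sets $\mathcal K^e$ with $e$ rational cover $\mathcal K$. By Baire's theorem, there are a rational $e$ and an open set $\mathcal O=B'\times(t_1,t_2)\subset B\times(0,T)$ such that $\emptyset\ne\mathcal K\cap\mathcal O\subset\mathcal K^e$. Pick $(z_0,t_0)\in\mathcal K_0\cap\mathcal O$.

For $z$ near $z_0$ we have $\Phi(z,t_0)<\Phi(z,t_1)$. Let $t(z)\in(t_1,t_0]$ be the first time at which $\Phi(z,\cdot)$ equals $\Phi(z,t_0)$. Considering slightly larger values that are taken only once, we see that $(z,t(z))\in\mathcal K\cap\mathcal O$. Hence $(z,t_0)$ has a minimizer with direction $e$. So $D_z\Phi(\cdot,t_0)=-e$ a.e. near $z_0$, and
\begin{equation}\label{affine}
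\Phi(z,t_0)=\Phi(z_0,t_0)-e\cdot(z-z_0)\qquad\text{for $z$ near $z_0$.}
\end{equation}

3) \textit{The contradiction.} Let $\Delta_0=\Delta(z_0,t_0)=\Phi(z_0,t_0)-\beta t_0>0$. Since $\Phi(z_0,t)<\Phi(z_0,t_0)$ for $t>t_0$, there are $T_j\downarrow0$ and $x_i^j\in E^i(t_0+T_j)$ with
\begin{equation}\label{closer}
|x_2^j-x_1^j-z_0|<\Delta_0-\beta T_j.
\end{equation}
Along a subsequence $x_i^j\to\hat x_i$, and $(\hat x_1,\hat x_2,t_0)$ is a minimizer for $(z_0,t_0)$. By \eqref{affine} its direction is $e$, so $\hat x_2-\hat x_1=z_0+\Delta_0e$.

Let $x_i\in E^i(t_0)$ be such that $v=(x_2-\hat x_2)-(x_1-\hat x_1)$ is small, and put $z=z_0+P_ev$. By \eqref{affine},
$$\Delta_0+e\cdot v=|x_2-x_1-z|\ge\Phi(z,t_0)-\beta t_0=\Delta_0.$$
This is \eqref{F}. But \eqref{closer} gives $\sum_ie^i\cdot(x_i^j-\hat x_i)>\beta T_j$, contrary to Lemma \ref{lem:facet}.
\end{proof}

\subsection{Convergence -- the proofs of Theorems \ref{thm:main} and \ref{thm:comp}}
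Suppose that
$$\textstyle\liminf_*v^\ep<\ell_2<\ell_1<\limsup^*u^\ep$$
at some point. Then there are sequences $\ep_k^1,\ep_k^2\to0$ such that this point lies in the upper limits of both
$$E^1_k=\{(u^{\ep_k^1})^*\ge\ell_1\}\qquad\text{and}\qquad E^2_k=\{(v^{\ep^2_k})_*\le\ell_2\}.$$
These sets are subflows of $G^1=G$ and $G^2=\widetilde{G'}$, and \eqref{opp} holds by \eqref{refl}. The initial sets $\{u_0\ge\ell_1\}$ and $\{v_0\le\ell_2\}$ are closed and disjoint. One of them is bounded, since $u_0(\infty)\le v_0(\infty)$. As \eqref{opp} is symmetric in the two laws, Lemma \ref{lem:nojump}(c) and Theorem \ref{thm:avoid} give a contradiction. This proves Theorem \ref{thm:comp}.

When $v^\ep=u^\ep$, it follows that the two half-relaxed limits agree. They are then continuous, and the convergence is locally uniform. This is Theorem \ref{thm:main}.\qed

\begin{proof}[Proof of Proposition \ref{prop:limit}]
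By reflection it is enough to prove the first claim in each part. Let $\ep_k\to0$ and $u_k=(u^{\ep_k})^*$.

(a) We may assume that the maximum is strict. It is then the limit of maximum points $(x_k,t_k)$ of $u_k-\phi$ in a fixed neighbourhood. In this neighbourhood, $(x_k,t_k)$ minimizes $\phi$ on the subflow $\{u_k\ge u_k(x_k,t_k)\}$. Now use Lemma \ref{lem:micro}(a) and (c).

(b) Suppose $u(\bar x,T)>\ell$ and $e\cdot\bar x>b+sT$ for some $s>H_e(\zeta)$. Choose $p_k\to0$ in $e^\perp$ with $p_k/(\sqrt{\ep_k}+|p_k|)\to\zeta$. Maximize $(e-p_k)\cdot x-st$ over the uniformly bounded sets $\{u_k\ge\ell\}\cap\{t\le T\}$. The lower limit of the maxima exceeds $b$, so by Lemma \ref{lem:nojump}(c) the maximizing times stay away from $0$. Lemma \ref{lem:meso} with $\gamma_k=0$ gives $s\le H_e(\zeta)$, a contradiction.
\end{proof}

\section{Quasilinear laws and the proof of Theorem \ref{thm:ex}}\label{sec:ex}

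In this section we compute the effective velocities of the law
\begin{equation}\label{iso}
m(x/\ep)V=\tr X+f(x/\ep),
\end{equation}
where $m>0$ and $f$ are Lipschitz and periodic. Let $\langle\cdot\rangle$ denote the mean over $\T^d$, and $\langle\cdot\rangle_{n,y}$ the mean over $\T_{n,y}$.

\begin{lem}\label{lem:avg}
For the law \eqref{iso}, $\bG(X,n,y)=(\tr X+\langle f\rangle_{n,y})/\langle m\rangle_{n,y}$.
\end{lem}

\begin{proof}
Call the right hand side $c$. On $n^\perp$, the function $z\mapsto(cm-\tr X-f)(y+z)$ is a uniform limit of trigonometric polynomials without constant term. Each of these is the Laplacian of a bounded smooth function. So for every $\eta>0$ there is a bounded smooth $w$ with $|G(X+D^2w,n,y+z)-c|\le\eta$. Comparison for \eqref{disc} gives $|g_\mu(y)-c|\le\eta+2\mu\sup|w|$.
\end{proof}

For rational $e$, let $m_e(\sigma)=\langle m\rangle_{e,\sigma e}$, and define $f_e$ in the same way. With $\chi(\xi)=\xi+\theta W(\xi)$, equation \eqref{ode} becomes
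\begin{equation}\label{odeq}
|\zeta|^2W''=H\,m_e(\chi)\chi'-f_e(\chi).
\end{equation}
Integration over a period gives
\begin{equation}\label{Hform}
H_e(\zeta)\,\langle m\rangle=\frac1\varpi\int_0^\varpi f_e(\chi)\,d\xi\qquad\text{for }\zeta\ne0.
\end{equation}

\begin{rem}
If $f$ is constant, then $H_e\equiv f/\langle m\rangle$, by \eqref{Hform} and the formula for $\zeta=0$. Theorem \ref{thm:comp} then shows that the limit is the level set flow of the averaged law $\langle m\rangle V=\tr X+f$. So under a constant force, an oscillating drag alone does not produce the effect in Theorem \ref{thm:ex}.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
The law \eqref{example} has the form \eqref{iso}, where $f$ and $m$ depend only on $\sigma=y_d$:
$$f(\sigma)=1+\tfrac12\cos2\pi\sigma,\qquad m(\sigma)=f(\sigma)\big(1+\tfrac12\sin2\pi\sigma\big).$$
Note that $\langle f\rangle=\langle m\rangle=\langle m/f\rangle=1$.

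1) \textit{The averaged law and the planes.} If $n\ne\pm e_d$, Lemma \ref{lem:avg} gives $\bG(X,n,y)=\tr X+1$. Hence $H_e\equiv1$ for rational $e\ne\pm e_d$. Moreover, $H_{\pm e_d}(0)$ is the harmonic mean of $f/m$, which is $1$.

2) \textit{A faster wave.} Let $e=e_d$, so that $\varpi=1$, $m_e=m$, and $f_e=f$. Let $0<|\zeta|<1$ and $H=H_e(\zeta)$. By \eqref{Hform} and $\int_0^1f(\chi)\chi'\,d\xi=1$,
$$\frac{H-1}{\theta}=-\int_0^1f(\chi)W'\,d\xi.$$
Let $|\zeta|\uparrow1$. By \eqref{Wbd}, $W$ stays bounded in $C^2$, so $\chi\to\xi$ in $C^1$ and $H\to1$. By \eqref{odeq}, $W''\to m-f=\frac12f\sin2\pi\xi$ uniformly. Integrating by parts, we get
$$\frac{H-1}\theta=\int_0^1\frac{\sin2\pi\xi}{4\pi}\,W''\,d\xi+o(1)\ \longrightarrow\ \frac1{8\pi}\int_0^1f(\xi)\sin^22\pi\xi\,d\xi=\frac1{16\pi}.$$
So we can fix $\zeta$ with $H=H_{e_d}(\zeta)>1$.

3) \textit{Closing a hole.} Let $u_0=\min\{|x|,R+1\}$. Apply Proposition \ref{prop:limit}(b) with $\ell=R$, first to $(e_d,\zeta)$ and then to $(-e_d,0)$. This gives
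$$\{u(\cdot,t)<R\}\subset\{-R+Ht\le x_d\le R-t\},$$
and the set on the right is empty for $t>2R/(1+H)$.

For the level set solution of $V=\tr X+1$, the corresponding set is a ball whose radius solves $\rho'=-1-(d-1)/\rho$, $\rho(0)=R$. This ball exists until the time
$$R-(d-1)\log\Big(1+\frac R{d-1}\Big),$$
which exceeds $2R/(1+H)$ for large $R$. Hence the two functions differ.
\end{proof}

\end{document}
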